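# Pairs of simplices and mixed Tate motives over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beilinson, Goncharov, MacPherson, Schechtman and Varchenko proposed that scissors congruence classes of pairs of projective simplices form the Hopf algebra of mixed Tate motives. We prove this for number fields, in all weights. For every infinite field, we show that the scissors congruence algebra is spanned by iterated integrals and that its space of indecomposables is the Goncharov Lie coalgebra of Kupers, Rudenko and Sierra.

## 1. Introduction

Throughout, $F$ is an infinite field and all coefficients are rational.

A *simplex* in $\mathbb P^n(F)$ is an ordered spanning set of $n+1$ points. Its *faces* are the spans of its nonempty proper subsets. A pair $(L;M)$ of simplices is *admissible* if $L$ and $M$ have no common face. Over $\mathbb C$, such a pair defines the Aomoto polylogarithm $\int_M\omega_L$, where $\omega_L$ has logarithmic poles on the facets of $L$.

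The space $A_n(F)$ of [BMS, BGSV] is generated by admissible pairs, subject to:

1. skew symmetry in $L$ and in $M$;
2. additivity, $\sum_i(-1)^i(l_0,\dots,\widehat{l_i},\dots,l_{n+1};M)=0$, and likewise in $M$, where degenerate terms are omitted and all other terms must be admissible;
3. invariance under $\mathrm{PGL}_{n+1}(F)$.

Put $A_0=\mathbb Q$. These papers define a product, and a coproduct on generic pairs. They conjecture that $A_\bullet(F)$ is the Hopf algebra of mixed Tate motives over $F$, so that the complex
$$A_n\longrightarrow\bigoplus_{0<k<n}A_k\otimes A_{n-k}\longrightarrow\cdots\longrightarrow A_1^{\otimes n}\tag{1.1}$$
computes motivic cohomology of weight $n$.

For a number field, the Hopf algebra $\mathcal H(F)$ of framed mixed Tate motives exists [DG]. Goncharov constructed a canonical map
$$h:A_n(F)\to\mathcal H_n(F)$$
and conjectured that it is an isomorphism [G2, Theorem 5.1 and Conjecture 5.2]. On generic pairs $h$ respects the coproduct, since the formula in [BMS, BGSV] is the coproduct of the framed relative cohomology of the pair.

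**Previous results.** Weights one and two are treated in [BGSV]. Goncharov [G1] and Zhao [Z] related weight three to the trilogarithmic complex. Recently, Kupers, Rudenko and Sierra defined a Lie coalgebra $\mathcal G(F)$ and presented it by correlators [KRS1]. For number fields they identified it with the indecomposables of $\mathcal H(F)$ [KRS2]. This implies that $h$ is surjective. They leave the comparison with $A_\bullet(F)$ open [KRS1, §1.1.3], and I know of no injectivity result in any weight $n\ge4$.

**Theorem A.** *For every number field $F$ and every $n$, the map $h:A_n(F)\to\mathcal H_n(F)$ is an isomorphism.*

Consequently the coproduct extends to all admissible pairs, and the finite-dimensional graded comodules over $A_\bullet(F)$ are the mixed Tate motives over $F$. By [DG], the complex (1.1) has cohomology $K_{2n-1}(F)_{\mathbb Q}$ at its first term and is exact elsewhere.

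Call $a=(a_1,\dots,a_n)$ *generic* if $0,a_1,\dots,a_n,1$ are distinct. Let $I(a)\in A_n(F)$ be the pair of the integral
$$\int_{0\le t_1\le\dots\le t_n\le1}\ \prod_i\frac{dt_i}{t_i-a_i}.$$

**Theorem B.** *For every infinite field, $A_\bullet(F)$ is a commutative algebra, spanned by the $I(a)$ with $a$ generic. There is an isomorphism of graded vector spaces $A_+/A_+^2\cong\mathcal G(F)$ sending $I(a)$ to*
$$I^{\mathcal G}(a)=\operatorname{Cor}(1,a_1,\dots,a_n)-\operatorname{Cor}(0,a_1,\dots,a_n).$$

For general fields I do not construct the coproduct or compute the cohomology of (1.1).

**The method.** Markarian [M] obtains linear relations between periods without Stokes' formula. He integrates fibrewise over $\mathcal M_{0,4}$ and applies, to one fibre factor only, an element of the Klein four-group, which acts trivially on the base. Stokes' formula is also absent from the definition of $A_n$, and one step of our argument resembles his.

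The Klein involution exchanging the poles $a,b$ and the endpoints $c,d$ of a one-dimensional fibre is not linear in the base variables. It becomes linear if we cut the fibre at infinity into four pieces, such as $([a,\infty];[c,\infty])$, and apply to each piece its own homothety, here $t\mapsto a+c-t$. However, the pieces diverge.

In our proof, we cut every pair into divergent cones (§3), filter by divergences so that the graded pieces are fibred, and apply homotheties to one factor only (§4). In homological form, this last step is the classical "centre kills" argument; compare [NS]. The formalism of Steinberg modules comes from [CRR, KRS1].

## 2. Admissible pairs and Steinberg modules

For a $d$-dimensional space $V$, the Steinberg module $\mathrm{St}(V)$ is generated by the simplices $[v_1,\dots,v_d]$ of $\mathbb P(V)$, modulo skew symmetry and additivity. We put $\mathrm{St}(0)=\mathbb Q$.

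Sending a simplex to the signed sum of its complete flags embeds $\mathrm{St}(V)$ in the vector space on complete flags, as the top homology of the Tits building [LS]. Taking annihilators gives a duality $\mathrm{St}(V)\cong\mathrm{St}(V^*)$, normalized to send a basis to its dual basis.

Put $S(V)=\mathrm{St}(V)\otimes\mathrm{St}(V)$. Concatenation in both factors gives a commutative product $S(V_1)\otimes S(V_2)\to S(V_1\oplus V_2)$. For a subspace $W$, keeping the pairs of flags that both contain $W$ defines the *residue*
$$r_W:S(V)\to S(W)\otimes S(V/W).$$
For $0\ne W\ne V$, it kills a pair of simplices unless $W$ is a common face. On a pair with that common face, it takes the induced pairs in $W$ and $V/W$. Each element has only finitely many nonzero residues.

For $x_i\in S(V_i)$ and $W_i=W\cap V_i$, we have
$$r_W(x_1x_2)=\begin{cases}r_{W_1}(x_1)\,r_{W_2}(x_2)&\text{if }W=W_1\oplus W_2,\\0&\text{otherwise.}\end{cases}\tag{2.1}$$
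For $U\subset W$, we have
$$(r_U\otimes1)r_W=(1\otimes r_{W/U})r_U.\tag{2.2}$$
Define
$$\mathrm{Adm}(V)=\bigcap_{0\ne W\ne V}\ker r_W.$$

**Proposition 2.1.** *Let $\dim V=n+1\ge2$. The space generated by admissible pairs modulo relations 1 and 2 maps isomorphically onto $\mathrm{Adm}(V)$. Hence $A_n(F)=\mathrm{Adm}(V)_{\mathrm{GL}(V)}$.*

*Proof.* Let $\Delta$ be the full simplex on the set $\mathbb P(V)$. Let $\mathcal X\subset\Delta\times\Delta$ consist of the cells $\mathbf l\times\mathbf m$ for which no nonzero proper subspace is spanned both by a subset of $\mathbf l$ and by a subset of $\mathbf m$. Let $\mathcal X'$ be the subcomplex on which $\mathbf l$ or $\mathbf m$ fails to span $V$.

There are no relative cells of dimension below $2n$, and those of dimension $2n$ are the admissible pairs. Those of dimension $2n+1$ give exactly the permitted additivity relations, because an independent subset of a spanning set extends to a basis within that set. So the space in question is $H_{2n}(\mathcal X,\mathcal X')$.

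Let $\mathcal Q$ be the poset of pairs $(U,U')$ of nonzero subspaces. Let $\mathcal P\subset\mathcal Q$ omit the pairs $(W,W)$ with $W\ne V$. Primes on these posets will mean that $(V,V)$ is removed. Taking spans maps the face poset of $\mathcal X$ to $\mathcal P$.

We claim that the subcomplex $\mathcal X(U,U')$ lying below any $(U,U')\in\mathcal P$ is contractible. By symmetry, assume $U\not\subset U'$ or $U=U'=V$. Given a finite subcomplex, choose $u\in\mathbb P(U)$ outside all proper subspaces of $V$ spanned by its $\mathbf m$-vertices. This is possible because $F$ is infinite and none of those subspaces contains $U$. Adding $u$ to each $\mathbf l$ keeps the cells in $\mathcal X(U,U')$. The finite subcomplex therefore deforms into the product of $\{u\}$ with the full simplex on $\mathbb P(U')\setminus\{u\}$. This proves the claim.

Quillen's fibre lemma [Q, Proposition 1.6] now gives
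$$H_{2n}(\mathcal X,\mathcal X')=H_{2n}(\mathcal P,\mathcal P').$$
The same argument for $\Delta\times\Delta$ gives, compatibly, $S(V)=H_{2n}(\mathcal Q,\mathcal Q')$.

The order complex of $\mathcal Q$ has dimension $2n$. Thus the first group is the subgroup of relative cycles supported on maximal chains that avoid every $(W,W)$ with $W\ne V$. A maximal chain is a shuffle of two complete flags. By the Eilenberg–Zilber formula, its coefficient in the cycle of $x\in S(V)$ is, up to sign, the coefficient of that pair of flags in $x$. Two flags have a shuffle through $(W,W)$ exactly when both contain $W$. So the subgroup is $\mathrm{Adm}(V)$. ∎

Duality identifies $\mathrm{Adm}(V)$ with $\mathrm{Adm}(V^*)$. Hence imposing additivity for facets, instead of or together with additivity for vertices, gives the same $A_n$. This reconciles the conventions in the literature.

**Lemma 2.2.** *For a fixed hyperplane $H$, and for a fixed line $\ell$, respectively,*
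$$\mathrm{St}(V)=\bigoplus_{\ell\not\subset H}[\ell]\cdot\mathrm{St}(H),\qquad \mathrm{St}(V)=\bigoplus_{H\not\supset\ell}[\ell]\cdot\mathrm{St}(H).$$
*Each summand is a copy of $\mathrm{St}(H)$.*

*Proof.* Suppose two vertices $a,b$ of a simplex lie outside $H$, and let $c$ be the point where their line meets $H$. The relation $[a,b,\dots]=[a,c,\dots]+[c,b,\dots]$ lowers the number of vertices outside $H$. So the summands span. Keeping the flags that begin with $\ell$, and identifying $V/\ell$ with $H$, recovers the $\ell$-component. The second statement is dual to the first. ∎

The first decomposition writes a polytope as the sum of its tangent cones, as in Brion's formula [B].

## 3. The algebra of cones

A *module* $X$ is a functor from finite-dimensional $F$-spaces and their isomorphisms to $\mathbb Q$-spaces. Write $X_k$ and $X_+$ for its parts in dimension $k$ and in positive dimension. Put
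$$(X\odot Y)(E)=\bigoplus_{E=W\oplus W'}X(W)\otimes Y(W'),\qquad (X\circ Y)(E)=\bigoplus_{W\subset E}X(W)\otimes Y(E/W),$$
and
$$H_*(X)=\bigoplus_nH_*(\mathrm{GL}_n(F),X(F^n)).$$
By Shapiro's lemma and the Künneth formula, $H_*(X\odot Y)=H_*(X)\otimes H_*(Y)$. An *equivalence* is a map inducing an isomorphism on $H_*$. Algebras are commutative algebras for $\odot$, and $QX=X_+/X_+^2$.

Let $T(E)=S(E)\otimes\mathbb Q[E]$, with elements written $\sum x_q\{q\}$. The first Steinberg factor represents poles through the origin, and the second a cone with apex $q$. This is an algebra under
$$x\{q\}\cdot x'\{q'\}=xx'\{q+q'\}.$$
Define
$$\delta_W:T(E)\to S(W)\otimes T(E/W),\qquad x\{q\}\mapsto r_W(x)\{q\bmod W\},$$
and put $\varepsilon=\delta_E:T(E)\to S(E)$. The maps $\delta_W$ satisfy the analogues of (2.1) and (2.2). Set
$$N(E)=\Big\{\sum x_q\{q\}:\ r_Ux_q=0\text{ whenever }q\in U\subsetneq E\Big\},$$
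$$D(E)=\{m\in N(E):\ \delta_Wm=0\text{ for all }W\ne0\}.$$
By (2.1), both are subalgebras of $T$. For $E\neq0$, the case $U=0$ forces $x_0=0$. Given $x$, we have $x\{q\}\in N(E)$ for all $q$ outside a finite union of proper subspaces. In particular, $\varepsilon:N\to S$ is onto.

Let $V=F\oplus E$ and $\hat q=(1,q)$. By Lemma 2.2, each element of $S(V)$ is uniquely a sum $\sum x_{p,q}\{p,q\}$, where $x_{p,q}\in S(E)$ and $x\{p,q\}=([\hat p]\otimes[\hat q])\cdot x$.

**Lemma 3.1.** *The map $x\{q\}\mapsto x\{0,q\}$ identifies $D(E)$ with the elements of $\mathrm{Adm}(V)$ supported on $p=0$. It has a left inverse*
$$\Psi:\mathrm{Adm}(V)\to D(E),\qquad x\{p,q\}\mapsto x\{q-p\},$$
*which is translation invariant and $\mathrm{GL}(E)$-equivariant.*

*Proof.* For $W\subset E$, the residue of $x\{p,q\}$ is $r_W(x)\{p\bmod W,q\bmod W\}$. Any other subspace has the form $W=F\hat b\oplus U$ with $U\subset E$. The residue there is $r_U(x)\{p,q\}$ if $p,q\in b+U$, and zero otherwise. Terms with different labels are independent, by Lemma 2.2. So admissibility means:

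- $r_Ux_{p,q}=0$ whenever $q-p\in U\subsetneq E$;
- for $0\ne W\subset E$, the sum of the $r_Wx_{p,q}$ over each pair of cosets of $W$ is zero.

The assertions follow. ∎

Let $B=H_0(D)$, a connected graded commutative algebra. Proposition 2.1 and Lemma 3.1 give a map
$$\beta:B_n\to A_n(F).$$
It is surjective, since any $L$ can be moved to $[\hat0,e_1,\dots,e_n]$.

For an ordered basis $e=(e_1,\dots,e_n)$ of $E$, put $|e|=\sum e_i$ and
$$J(e)=[e_1,\dots,e_n]\otimes[e_1,e_1+e_2,\dots,|e|].$$
For bases $e,e'$ of complementary subspaces, apply additivity to the collinear points $|e|$, $|e'|$, $|e|+|e'|$. This gives the recursion for the shuffle product, so
$$J(e)J(e')=\sum_{f\text{ a shuffle of }e,e'}J(f).\tag{3.1}$$
Hence the elements $J(e)\{|e|\}$ span a subalgebra $R\subset T$. Since $|e|$ lies in no proper coordinate subspace, $R\subset N$. The next lemma is a form of a basis theorem of [CRR].

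**Lemma 3.2.** *The elements $J(e)\{|e|\}$ are a basis of $R(E)$. The map $R\odot S\to T$ given by $m\otimes y\mapsto m\cdot y\{0\}$ is an isomorphism.*

*Proof.* Fix $q\ne0$. Apply Lemma 2.2 to the second factor of $S(E)$ with the line $Fq$. Then apply it to the first factor with each resulting hyperplane $H$. This gives
$$S(E)=\bigoplus_{H\not\ni q}\ \bigoplus_{q'\in H}S(H)\cdot([q-q']\otimes[q]).$$
Repeat with $(H,q')$ until the new point is zero. We obtain
$$S(E)=\bigoplus S(W')\cdot J(e_1,\dots,e_k),$$
summed over all decompositions $E=W'\oplus Fe_1\oplus\dots\oplus Fe_k$ with $\sum e_i=q$. This is the assertion for the $q$-component. The component $q=0$ is immediate. ∎

By induction and (3.1), the $J(e)$ span $S(E)$, so $\varepsilon:R\to S$ is onto. Since $QT(E)=QS(E)\otimes\mathbb Q[E]$, the lemma also gives
$$QR(E)=QS(E)\otimes\mathbb Q[E\setminus0].\tag{3.2}$$

For generic $a$, we lift $I(a)$ to $D(F^n)$ by moving the point $a$ to the origin. The pair is admissible because no vertex of the integration simplex lies on a pole. Taking tangent cones at the vertices $(0^k,1^{n-k})$, we get
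$$I(a)=\sum_{k=0}^n(-1)^kJ(e_k,\dots,e_1)\Big\{-\sum_{i\le k}a_ie_i\Big\}\cdot J(e_{k+1},\dots,e_n)\Big\{\sum_{i>k}(1-a_i)e_i\Big\}.\tag{3.3}$$
Regard the $(e_i,a_i)$ as letters. By (3.1), each of the two factors is multiplicative for shuffles. Deconcatenation respects shuffles, so the sum is multiplicative too. Thus, for generic $a,a'$ with disjoint entries,
$$I(a)I(a')=\sum_{b\text{ a shuffle of }a,a'}I(b)\quad\text{in }B.\tag{3.4}$$
The underlying identity in $D$ is the standard triangulation of a product of simplices. So our product is the usual Cartesian one.

## 4. Fibrewise symmetries

**Lemma 4.1.** *Let $G=U\rtimes\Gamma$, with $U$ the additive group of an $F$-space. Let $Z$ be a $\mathbb Q[G]$-module on which $U$ acts trivially. If $\operatorname{char}F=0$, assume that some central element of $\Gamma$ acts trivially on $Z$ and by multiplication by $2$ on $U$. Then $H_*(\Gamma,Z)\cong H_*(G,Z)$.*

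*In particular, $S_k\odot X\to S_k\circ X$ and $X\odot S_k\to X\circ S_k$ are equivalences for every module $X$.*

*Proof.* We have $H_j(U,\mathbb Q)=\Lambda^j(U\otimes_{\mathbb Z}\mathbb Q)$, which vanishes for $j>0$ in positive characteristic. In characteristic zero, the central element acts on $H_j(U,\mathbb Q)\otimes Z$ by $2^j$. It must act trivially on the homology of $\Gamma$ with these coefficients, so that homology vanishes for $j>0$. Now apply the Hochschild–Serre spectral sequence.

For the last assertion, Shapiro's lemma compares a Levi subgroup with its parabolic subgroup. Use the homothety of ratio $2^{\pm1}$ on the factor carrying $S_k$, on which scalars act trivially. ∎

**Proposition 4.2.** *The inclusion $R\to N$ is an equivalence.*

*Proof.* We use induction on $n=\dim E$, the case $n=0$ being clear. Let $G^k\subset T(E)$ be spanned by the $x\{q\}$ such that $r_Ux=0$ whenever $q\in U$ and $\dim U<k$. Then $G^0=T(E)$ and $G^n=N(E)$.

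By (2.2), the residues at the $k$-dimensional subspaces $U\ni q$ give an injection
$$G^k/G^{k+1}\to(N_k\circ S)(E).$$
Let $E=U\oplus U'$ with $\dim U=k$, and take $m\in N(U)$ and $y\in S(U')$. By (2.1), $m\cdot y\{0\}$ lies in $G^k$ and maps to $m\otimes y$. So the injection is bijective.

The isomorphism of Lemma 3.2 is therefore filtered, and it induces $R_k\odot S\to N_k\circ S$ on graded pieces. For $k<n$ these maps are equivalences, by induction and Lemma 4.1. The five lemma gives the case $k=n$. ∎

Let $C(E)=QS(E)\otimes\mathbb Q[E\setminus0]_0$, where the subscript denotes combinations with coefficient sum zero. By (3.2), $C=\ker(QR\to QS)$. Write $\bar x$ for the class of $x$ in $QS$.

**Proposition 4.3.** *The map $\sum x_q\{q\}\mapsto\sum\bar x_q\{q\}$ induces an isomorphism $QB\cong H_0(C)$.*

*Proof.* **Step 1: a filtration.** Let $\Phi_kN$ be the common kernel of the $\delta_W$ with $\dim W>k$. It is a $D$-submodule, by (2.1). By (2.2), the $\delta_W$ with $\dim W=k$ give an injection
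$$\mathrm{gr}_kN\to S_k\circ D.$$
Let $E=W\oplus W'$ with $\dim W=k$, and take $m\in N(W)$ and $d\in D(W')$. Then $\delta_U(md)=0$ unless $U\subset W$, and $\delta_W(md)=\varepsilon(m)\otimes d$. Since $\varepsilon$ is onto, the injection is bijective. Lemma 4.1 now gives a $D$-linear equivalence
$$S_k\odot D\to\mathrm{gr}_kN.\tag{4.1}$$

**Step 2: the bar complex.** For a $D$-module $X$, let $\mathrm{Bar}(X)$ be the reduced bar complex with terms $X\odot D_+^{\odot p}$, $p\ge0$. The map $\varepsilon$ gives an augmentation $\mathrm{Bar}(N)\to S$. Filter the source by $\Phi$ and the target by dimension. These filtrations are finite on each $E$. Consider
$$\mathrm{Bar}(S_k\odot D)\to\mathrm{Bar}(\mathrm{gr}_kN)\to S_k.$$
The first map is a termwise equivalence, by (4.1). The composite is a quasi-isomorphism, because $S_k\odot D$ is free over $D$. Hence $\mathrm{Bar}(N)\to S$ is an isomorphism on $\mathrm{GL}$-hyperhomology.

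Put $K=\ker(\varepsilon:N\to S)$. As $\varepsilon$ is onto, the map
$$\big[\cdots\to N\odot D_+^{\odot2}\to N\odot D_+\big]\longrightarrow K$$
is also an isomorphism on hyperhomology. In degree zero, this says that multiplication gives
$$H_0(N)\otimes_BB_+\cong H_0(K).$$
Reducing modulo $H_0(N_+)$, we obtain
$$QB\cong H_0(K/N_+K).\tag{4.2}$$

**Step 3: indecomposables.** We claim that $K\cap N_+^2=N_+K$. Suppose $\kappa=\sum m_im_i'\in K(E)$, with corresponding decompositions $E=E_i\oplus E_i'$ into nonzero summands. Choose $y\in E$, with components $y=y_i+y_i'$, such that all the elements $\varepsilon(m_i)\{y_i\}$ and $\varepsilon(m_i')\{y_i'\}$ lie in $N$. They differ from $m_i$ and $m_i'$ by elements of $K$. So modulo $N_+K$,
$$\kappa\equiv\sum\varepsilon(m_i)\varepsilon(m_i')\{y\}=\varepsilon(\kappa)\{y\}=0.$$
This proves the claim. Since $\varepsilon$ is onto, it follows that $K/N_+K=\ker(QN\to QS)$.

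The inclusions $R\subset N\subset T$ and (3.2) now give maps
$$C\to K/N_+K\to C$$
whose composite is the identity. By Proposition 4.2 and the five lemma, $K\cap R\to K$ is an equivalence. The map $K\cap R\to K/N_+K$ factors through $C$, so $H_0(C)\to H_0(K/N_+K)$ is onto. Both displayed maps are therefore isomorphisms on $H_0$. Combine this with (4.2). ∎

## 5. Correlators

Under duality, $QS(E)$ is the module $\mathrm{St}^\infty(E^*)$ of [CRR, KRS1]. The class $\bar J(e)$ is their Steinberg correlator $\mathrm C[0:z_1:\dots:z_n]$, where $z$ is the basis dual to $e$. Write $p^e\in F^n$ for the coordinates of $p\in E$ in the basis $e$. Write $\bar J$ for the class attached to the standard basis of $F^n$. We use two known results.

**(K1)** ([CRR]; [KRS1, §1.3.1].) Identify $F^n$ with $F^{n+1}/F(1,\dots,1)$ by $x\mapsto(0,x)$. Then $\bar J$ is invariant under the cyclic shift.

**(K2)** ([KRS1, Theorem C.a].) The space $\mathcal G_n(F)$ is generated by symbols $\operatorname{Cor}(x_0,\dots,x_n)$ with the $x_i\in F$ not all equal. The relations are translation invariance, cyclic symmetry, the shuffle relations in $x_1,\dots,x_n$, and the *decomposition relations*:
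$$\operatorname{Cor}(0,p^e)-\operatorname{Cor}(0,q^e)=\sum_f\lambda_f\operatorname{Cor}(0,p^f).\tag{5.1}$$
Here $p,q\ne0$, and $\bar J(e)=\sum\lambda_f\bar J(f)$ is the expansion in bases with $|f|=q$. Moreover, the correlators with distinct arguments span $\mathcal G_n(F)$.

The expansion in (5.1) exists and is unique up to shuffles, by (3.2). It is written out explicitly in [KRS1], but we do not need the formula. Taking $q=|e|$ gives $\operatorname{Cor}(0,1,\dots,1)=0$.

**Proposition 5.1.** *There is an isomorphism $QB_n\cong\mathcal G_n(F)$ sending $I(a)$ to $I^{\mathcal G}(a)$.*

*Proof.* Fix $p\ne0$. By Lemma 3.2 and the shuffle relations, the rule $\bar J(f)\{|f|\}\mapsto-\operatorname{Cor}(0,p^f)$ defines a map $\gamma:QR(E)\to\mathcal G_n$. By (5.1),
$$\gamma\big(\bar J(e)(\{q\}-\{q'\})\big)=\operatorname{Cor}(0,q^e)-\operatorname{Cor}(0,q'^{\,e}).\tag{5.2}$$
The elements on the left span $C(E)$, so $\gamma$ descends to $H_0(C)_n$.

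For the inverse, put $\mathbf 1=(1,\dots,1)$ and
$$c(x_0,\dots,x_n)=\bar J\big(\{(x_1-x_0,\dots,x_n-x_0)\}-\{\mathbf 1\}\big)\in H_0(C)_n.$$
These elements span $H_0(C)_n$. We check that they satisfy the relations of (K2).

- Translation invariance is clear.
- The shuffle relations follow from (3.1).
- The decomposition relations follow by tensoring $\bar J(e)=\sum\lambda_f\bar J(f)$ with $\{p\}-\{q\}$.
- By (K1), the cyclic shift changes $c$ by a constant independent of the $x_i$. The shift has finite order, so this constant is zero.

Thus $\operatorname{Cor}\mapsto c$ is a well-defined surjection. By (5.2), $\gamma$ is its left inverse, so both are isomorphisms. Now apply Proposition 4.3.

In (3.3), the terms with $0<k<n$ are products. Since $\varepsilon I(a)=0$, the image of $I(a)$ in $C$ is $\bar J(\{\mathbf 1-a\}-\{-a\})$. Applying $-1\in\mathrm{GL}_n$ and then (5.2) gives $I^{\mathcal G}(a)$. ∎

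**Lemma 5.2.** *For every finite set $\Sigma\subset F$, the space $B_n$ is spanned by the $I(a)$ with $a$ generic and all $a_i\notin\Sigma$.*

*Proof.* Let $\mathcal G'\subset\mathcal G_n$ be spanned by the images of these elements. Take distinct $x_0,\dots,x_n$. Scalars fix $\bar J$, so (5.2) gives
$$\operatorname{Cor}(b,x_1,\dots,x_n)-\operatorname{Cor}(x_0,x_1,\dots,x_n)=I^{\mathcal G}(a),\qquad a_i=\frac{x_i-x_0}{b-x_0}.$$
This lies in $\mathcal G'$ for all but finitely many $b$. By cyclic symmetry we may replace each argument in turn by a general one. Hence all correlators with distinct arguments have the same class modulo $\mathcal G'$. That class is zero, by a shuffle relation if $n\ge2$ and by $\operatorname{Cor}(0,1)=0$ if $n=1$. So $\mathcal G'=\mathcal G_n$.

By Proposition 5.1, only products remain. By induction on $n$, they are spanned by the $I(a)I(a')$ in which $a$ avoids $\Sigma$, and $a'$ avoids both $\Sigma$ and the entries of $a$. Apply (3.4). ∎

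## 6. Proof of Theorem A

Let $F$ be a number field. We use the following facts.

- For generic $a$, the class $h(I(a))$ is the motivic iterated integral $I^{\mathcal M}(0;a;1)$. Both are represented by the framed motive $H^n(\mathbb A^n\setminus L,M\setminus L)$, where $L\cup M$ denotes the normal crossing divisor of affine facets. These integrals satisfy the shuffle product formula [G2, G3].
- The motivic realization $\mathcal G(F)\to Q\mathcal H(F)$ sends $I^{\mathcal G}(a)$ to the class of $I^{\mathcal M}(0;a;1)$ [KRS1], and it is an isomorphism [KRS2].

By Lemma 5.2, $B_k\otimes B_l$ is spanned by the tensors $I(a)\otimes I(a')$ with $a,a'$ generic and disjoint. By (3.4), $h\beta:B\to\mathcal H(F)$ is therefore an algebra homomorphism. By Proposition 5.1 and Lemma 5.2, it induces the motivic realization on indecomposables, and this is an isomorphism.

Choose a graded linear section $QB\to B_+$. It gives algebra maps
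$$\mathrm{Sym}(QB)\twoheadrightarrow B\xrightarrow{\ h\beta\ }\mathcal H(F).$$
A connected graded commutative Hopf algebra over $\mathbb Q$ is a polynomial algebra on any lift of its indecomposables. So the composite is an isomorphism, and hence so is $h\beta$. Since $\beta$ is surjective, both $\beta$ and $h$ are isomorphisms. ∎

## 7. Proof of Theorem B

It remains to show that $\beta$ is injective over any infinite field. This amounts to showing that the choice of the hyperplane at infinity does not matter.

**Proposition 7.1.** *If $\dim E\ge2$ and $0\ne q\in E$, then*
$$\mathrm{Adm}(E)_{\mathrm{Stab}(q)}=\mathrm{Adm}(E)_{\mathrm{GL}(E)}.$$

*Proof.* For $E\ne0$, put
$$P(E)=\mathrm{Adm}(E)\otimes\mathbb Q[E\setminus0],\qquad D'(E)=\{m\in N(E):\delta_Wm=0\text{ for }0\ne W\ne E\}.$$
For $m\in D'(E)$, we have $\varepsilon(m)\in\mathrm{Adm}(E)$ and $m-\varepsilon(m)\{q\}\in D(E)$. Thus $D'=D_++P$.

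**Step 1: $P\to D'$ is an equivalence.** We use induction on $d=\dim E$. For $d=1$ the modules agree. For $0\le k<d$, define $Y_k\subset X_k\subset N(E)$ by imposing the following conditions for all $W$ with $k<\dim W<d$:
$$X_k:\ \ \delta_W\Big(\sum x_q\{q\}\Big)=0,\qquad\qquad Y_k:\ \ r_Wx_q=0\text{ for every }q.$$
Then $Y_0=P(E)$, $X_0=D'(E)$ and $Y_{d-1}=X_{d-1}=N(E)$. For $k>0$, residues give injections
$$\mathrm{gr}_kY\to\bigoplus_{\dim W=k}S(W)\otimes\mathrm{Adm}(E/W)\otimes\mathbb Q[E\setminus W],\qquad \mathrm{gr}_kX\to(S_k\circ D')(E).$$

The first is onto. By Proposition 2.1, it suffices to lift a tensor formed from $[u]\otimes[v]\in S(W)$, an admissible pair $[\bar l]\otimes[\bar m]$ in $E/W$, and a point $q\notin W$. Choose lifts $l,m$ such that all $u$-coordinates of $m_1$ in the basis $(u,l)$ are nonzero. A common face of $[u,l]$ and $[v,m]$ projects either to $0$ or onto $E/W$. In the second case it contains $l$ and $m_1$, so it is $E$. Thus all proper common faces lie in $W$, and $([u,l]\otimes[v,m])\{q\}$ is the required lift.

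The second injection is onto as well. Its image contains $S_k\circ P$ by the preceding paragraph, and $S_k\circ D_+$ by Step 1 of Proposition 4.3.

For $k>0$, the comparison map factors as
$$\mathrm{gr}_kY\to(S_k\circ P)(E)\to(S_k\circ D')(E).$$
The second arrow is a homology isomorphism, by induction and Lemma 4.1. By Shapiro's lemma, the first compares the stabilizers of $(W,q)$ and $(W,q\bmod W)$. Choose a complement $W'\ni q$ to $W$. These stabilizers are the semidirect products of $\mathrm{GL}(W)\times\mathrm{Stab}_{\mathrm{GL}(W')}(q)$ with $\mathrm{Hom}(W'/Fq,W)$ and $\mathrm{Hom}(W',W)$, respectively. Lemma 4.1 applies to both, using a homothety of $W$. The five lemma now gives the case $k=0$.

**Step 2: $H_0(D)_d\to H_0(D')_d$ is zero for $d\ge2$.** Duality on $F\oplus E$ identifies $D(E)$ with $D(E^*)$, by Lemma 3.1. So by Lemma 5.2, $H_0(D)_d$ is spanned by the duals of the generic $I(a)$.

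Let $\mathrm{Aff}_d$ be the space of affine functions of $t_1,\dots,t_d$. Put $t_0=0$, $t_{d+1}=1$ and $m_k=t_{k+1}-t_k$. The dual of $I(a)$ is
$$I^*(a)=[1,t_1-a_1,\dots,t_d-a_d]\otimes[m_0,\dots,m_d]\in\mathrm{Adm}(\mathrm{Aff}_d).$$
It lies in $D(E)$ for the splitting $\mathrm{Aff}_d=F\cdot1\oplus E$, where $E$ is spanned by the $t_i-a_i$.

As $a$ is generic, $m_k$ is proportional to $1+\xi_k$ for some $\xi_k\in E$. So $I^*(a)=\sum_{k=0}^dx_k\{\xi_k\}$. Restriction to the hyperplane $m_k=0$, with its standard coordinates, is an isomorphism $E\to\mathrm{Aff}_{d-1}$. It sends $\xi_k$ to $-1$, and it sends $x_k$ to the restriction of
$$(-1)^k[t_1-a_1,\dots,t_d-a_d]\otimes[m_0,\dots,\widehat{m_k},\dots,m_d].$$

Let $a^{(j)}$ denote $a$ with $a_j$ omitted. For $0<k<d$, the restricted functions $t_k-a_k$, $t_{k+1}-a_{k+1}$ and $1$ are collinear. Additivity then shows that the displayed element is
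$$I^*(a^{(k+1)})-I^*(a^{(k)}).$$
For $k=0$ it is $I^*(a^{(1)})$, and for $k=d$ it is $-I^*(a^{(d)})$. All these elements are admissible. Hence $I^*(a)\in P(E)$, and its class in $H_0(P)$ telescopes to zero. This proves Step 2.

**Conclusion.** For $x\in\mathrm{Adm}(E)$ and $g\in\mathrm{GL}(E)$, the element $x\{q\}-x\{g^{-1}q\}$ lies in $D(E)\cap P(E)$. By Steps 1 and 2, it vanishes in
$$H_0(P)_d=\mathrm{Adm}(E)_{\mathrm{Stab}(q)},$$
where it represents $x-gx$. ∎

Apply Proposition 7.1 to the dual of $V=F\oplus E$ and the linear form $(t,e)\mapsto t$. The stabilizer of this form is the affine group of $E$. So $A_n(F)$ is the space of coinvariants of $\mathrm{Adm}(V)$ under that group. By Lemma 3.1, $\Psi$ descends to a left inverse $A_n(F)\to B_n$ of the surjection $\beta$. Thus $B\cong A_\bullet(F)$, and Theorem B follows from Proposition 5.1 and Lemma 5.2. ∎

**Remark.** The linear analogue of Markarian's relation now holds in full. For any admissible element,
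$$\sum x_{p,q}\{p,q\}=\sum x_{p,q}\{q,p\}\quad\text{in }A_n(F),$$
because the images of the two sides under $\Psi$ differ by $-1\in\mathrm{GL}(E)$. In the dual projective space, $p$ and $q$ are sections of the $\mathbb P^1$-bundle given by projection from a point, and $x_{p,q}$ lives on the base. The relation exchanges poles and endpoints in every fibre and leaves the base unchanged.
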